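\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem*{known}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}

\begin{document}

\title{Mixing of the Pentagram Map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On closed and twisted $n$-gons the pentagram map is completely integrable, and its typical convex orbits are quasi-periodic. We prove that the opposite happens when $n=\infty$. The invariant Lebesgue measures on convex twisted $n$-gons converge to a probability measure on infinite convex polygons, and for this measure the pentagram map is a Kolmogorov automorphism. In particular, it is mixing of all orders and has no measurable integrals. The same holds for every generalized Gibbs ensemble built from the local conservation laws, and for every rule of labelling the vertices.

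The proof uses integrability. We construct a spectral transform that identifies a convex polygon with a pair of measures on an interval and solves the map by Cauchy two-matrix integrals. A random polygon becomes a gas of solitons, and we show that all of them escape.
\end{abstract}

\section*{Introduction}

The pentagram map $T$ of R. Schwartz~\cite{s92} replaces a plane polygon by the polygon cut out by its shortest diagonals. The new $i$-th vertex is the common point of the diagonals $(i-1,i+1)$ and $(i,i+2)$, and polygons are taken up to projective equivalence. The first question about this map is how a typical convex polygon behaves after a long time. For closed $n$-gons, and for twisted ones (those that close up after a projective transformation), the answer is given by integrability.

\begin{known}[\cite{ost10,ost13,sol}]
The pentagram map is completely integrable on twisted and on closed $n$-gons. Its square acts by translations on the Jacobians of generic spectral curves, and almost every convex closed $n$-gon moves quasi-periodically.
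\end{known}

Integrability has since been extended to higher dimensions and to other fields, see for instance~\cite{ks,iz,we}. These results concern a fixed number of vertices. The rule itself is local, and it defines an evolution on the space $\X$ of infinite convex polygons. Here we determine the long-time behavior of this evolution in equilibrium. The main result is Theorem~\ref{th-K}: nothing of the invariant tori survives in the limit $n\to\infty$.

A polygon is described by its corner coordinates $x_i,y_i$, which are recalled in Section~\ref{sec-def}. Our results consist of three theorems. The first one is a spectral transform adapted to convexity. For measures $\mu=\sum w_i\delta_{s_i}$ and $\nu=\sum w'_j\delta_{r_j}$ with finite support in $[0,1)$, and for $K=2k+a\ge0$, $L=2l+b\ge0$ with $a,b\in\{0,1\}$, put
\begin{equation}\label{tau}
\tau_{K,L}=\sum_{|I|=k,\ |J|=l}\ \prod_{i\in I}w_is_i^a\prod_{j\in J}w'_jr_j^b\;
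\frac{\Delta(s_I)^2\,\Delta(r_J)^2}{\prod_{i\in I,\,j\in J}(1-s_ir_j)},
\end{equation}
where $\Delta$ is the Vandermonde determinant. Set $\tau_{K,L}=0$ if $K<0$ or $L<0$, and
\begin{equation}\label{xy-tau}
x_{K,L}=\frac{\tau_{K+2,L+1}\,\tau_{K-1,L-1}}{\tau_{K+1,L+1}\,\tau_{K,L-1}},\qquad
y_{K,L}=\frac{\tau_{K+2,L+2}\,\tau_{K,L-1}}{\tau_{K+2,L+1}\,\tau_{K,L}}.
\end{equation}

\begin{thma}\label{th-spec}
The formulas $x_i=x_{i,i}$, $y_i=y_{i,i}$, $1\le i\le 2N-1$, define a bijection between pairs of probability measures with $N$ atoms each in $(0,1)$ and projective classes of convex closed $(2N+3)$-gons. It identifies the volume forms
\[
\prod_{i=1}^{2N-1}\frac{dx_i\,dy_i}{x_iy_i}\qquad\text{and}\qquad
\prod_{i=1}^{N}\frac{ds_i\,dr_i}{s_ir_i}\ \prod_{i=2}^N d\log\frac{w_i}{w_1}\;d\log\frac{w'_i}{w'_1}.
\]
For $2|t|<i<2N-2|t|$, the $i$-th corner coordinates of the $t$-th pentagram image are $x_{i,i+t}$ and $y_{i,i+t}$.
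\end{thma}

The pentagram map has infinitely many local conservation laws. The simplest one has density $x_0(1-x_{-1}y_{-1})$. Let $q$ be any real linear combination of these densities (Definition~\ref{def-q}), let $S$ be the shift of indices, and let $\beta>0$. The \emph{generalized Gibbs ensemble} on convex twisted $n$-gons is the probability measure
\[
\M_n={\rm const}\cdot\exp\Big(-\sum_{i=1}^n q\circ S^i\Big)\prod_{i=1}^n (x_iy_i)^{\beta-1}dx_i\,dy_i .
\]
For $\beta=1$ and $q=0$ it is the normalized Lebesgue measure.

\begin{thma}\label{th-gibbs}
As $n\to\infty$, the measures $\M_n$ converge weakly to a probability measure $\M$ on $\X$. This measure is invariant under $T$ and $S$, and it is mixing for $S$.
\end{thma}

Recall that an automorphism of a probability space is called \emph{Kolmogorov} if each of its non-trivial factors has positive entropy.

\begin{thma}\label{th-K}
For every $\beta>0$, every $q$, and all integers $(a,b)\ne(0,0)$, the map $T^aS^b$ is a Kolmogorov automorphism of $(\X,\M)$.
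\end{thma}

\begin{cor}
The pentagram map on $(\X,\M)$ is mixing of all orders and has countable Lebesgue spectrum. Its measurable integrals and eigenfunctions are constant. If $A$ and $B$ are bounded continuous functions of finitely many corner coordinates, then
\[
\lim_{t\to\infty}\ \lim_{n\to\infty}\int A\cdot(B\circ T^t)\,d\M_n=\int A\,d\M\int B\,d\M .
\]
\end{cor}

\begin{rem}
There is no preferred way to label the vertices of the image polygon, which is why all pairs $(a,b)$ are considered. If $|b|$ is much larger than $|a|$, mixing follows from Theorem~\ref{th-gibbs} and locality. The content of Theorem~\ref{th-K} lies in the other directions, which include $T$ itself and the symmetrically labelled square $T^2S^{-1}$.
\end{rem}

The closest earlier work concerns other integrable systems in infinite volume. Strong ergodic properties are classical for hard rods~\cite{agl}. Croydon and Sasada~\cite{cs} proved ergodicity of discrete KdV-type equations by means of a Burke property. Mixing of the KdV flow with white noise data, a flow constructed in~\cite{kmv}, is the subject of the recent preprint~\cite{kdv}. That paper, like ours, uses deformations attached to single eigenvalues. For the Toda lattice, Aggarwal~\cite{ag} established the effective velocities of quasiparticles. The KdV and Toda systems have self-adjoint Lax operators of second order. The Lax operator of the pentagram map has order three and is not self-adjoint, and convexity is a non-local constraint on its coefficients. Theorem~\ref{th-spec} takes the place of the spectral theorem.

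Several of our tools come from elsewhere.
\begin{itemize}
\item The sums~(\ref{tau}) are partition functions of the Cauchy two-matrix model~\cite{bgs}. The bilinear form of the pentagram map is known from~\cite{s08,gl,kv}. Our continued fraction is close to the transformations of Nikishin systems in~\cite{fl}.
\item The passage from a Gibbs ensemble to a log-gas, through a slowly varying parameter, follows Dumitriu--Edelman~\cite{de} and Spohn~\cite{sp}.
\item We use spectral averaging as in~\cite{sw}, boundary uniqueness for analytic functions as in Kotani theory, and Hopf's argument with asymptotic orbits.
\end{itemize}

The idea of the proof of Theorem~\ref{th-K} is the following. Each atom of $\mu$ or $\nu$ is a soliton. Almost every soliton has non-zero velocity, so a factor of zero entropy does not notice its passage. But the passage of a soliton translates the polygon by a lattice vector and changes the weights of the other atoms. We show that the change of weights is not noticed either. Hence a shift acts trivially on the factor, and the factor is trivial.

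\section{Convex polygons and their coordinates}\label{sec-def}

\begin{definition}
A finite or bi-infinite sequence of points $v_i\in\R{\rm P}^2$ is a \emph{convex polygon} if it has lifts to $\R^3$ whose determinants $[i,j,k]$ are positive for all $i<j<k$. Its \emph{corner coordinates} are
\[
x_i=\frac{[i-2,i-1,i+1]\,[i,i+1,i+2]}{[i-2,i,i+1]\,[i-1,i+1,i+2]},\qquad
y_i=\frac{[i-1,i+1,i+2]\,[i-2,i-1,i]}{[i-2,i-1,i+1]\,[i-1,i,i+2]}.
\]
We also write $z_{2i}=x_i$, $z_{2i+1}=y_i$ and $\theta_i=x_iy_i$.
\end{definition}

The corner coordinates of a convex polygon lie in $(0,1)$ and determine its projective class. Thus $\X$ is a Borel subset of $(0,1)^\Z$, and convex twisted $n$-gons are the points of $\X$ fixed by $S^n$. The pentagram map is given by the formulas~\cite{s08,ost10}
\begin{equation}\label{pent}
x_i\circ T=x_i\,\frac{1-\theta_{i-1}}{1-\theta_{i+1}},\qquad
y_i\circ T=y_{i+1}\,\frac{1-\theta_{i+2}}{1-\theta_i}.
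\end{equation}
Since $(x_iy_{i-1})\circ T=\theta_i$, the inverse map is local too. Both maps preserve convexity of closed polygons in $\R{\rm P}^2$. By locality they preserve $\X$.

Let $v_i$ be the vertices of the graph of a convex piecewise linear function. Let $\ell_i>0$ be the horizontal length of the side $v_iv_{i+1}$, and let $\kappa_i>0$ be the jump of the slope at $v_i$. Put
\[
p_{2i}=\ell_{i-2}/\ell_{i-1},\qquad p_{2i+1}=\kappa_{i-1}/\kappa_i,\qquad f_j=1+p_j+p_jp_{j+1}.
\]
The $p_j$ are arbitrary positive numbers. They determine, up to projective maps, the polygon together with the flag formed by the vertical point at infinity and the line at infinity. We have
\[
[i-1,i,i+1]=\ell_{i-1}\kappa_i\ell_i,\quad [i-2,i,i+1]=\ell_{i-1}\kappa_i\ell_if_{2i},\quad [i-2,i-1,i+1]=\ell_{i-2}\kappa_i\ell_if_{2i+1}.
\]
Therefore
\begin{equation}\label{miura}
z_j=\frac{p_jf_{j+1}}{f_jf_{j+2}},\qquad 1-z_jz_{j+1}\ge \frac1{f_j}.
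\end{equation}
With $g_j=(1+p_j)f_{j+1}/f_j$ one checks that
\begin{equation}\label{fg}
1/f_j=1-z_jg_{j+1},\qquad g_j=f_{j+1}/f_j+z_jf_{j+2}.
\end{equation}

\begin{lemma}\label{closed}
The coordinates $z_2,\dots,z_{4N-1}$ identify the classes of convex closed $(2N+3)$-gons with the domain $0<z_j<1/g_{j+1}$. Here $f_j,g_j$ are computed from~(\ref{fg}), starting from $f_j=g_j=1$ for $j\ge4N$. Formula~(\ref{miura}), with $p_j=0$ for $j\ge 4N$, parametrizes this domain by $p_2,\dots,p_{4N-1}>0$, and $\prod d\log z_j=\prod f_j^{-1}d\log p_j$.
\end{lemma}

\begin{proof}
Number the vertices $v_{-1},\dots,v_{2N+1}$. Send the side $v_{2N}v_{2N+1}$ to infinity, with $v_{2N+1}$ vertical. Convex polygons then become convex graphs with $\ell_{2N-1}=\kappa_{2N}=\infty$, and they are parametrized by $p_2,\dots,p_{4N-1}$. If the later variables are fixed, $z_j=(1-1/f_j)/g_{j+1}$ increases from $0$ to $1/g_{j+1}$ with $p_j$, and $\partial\log z_j/\partial\log p_j=1/f_j$.
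\end{proof}

\section{Tau functions and a Lax representation}

We write $m=(K,L)$, $e_1=(1,0)$, $e_2=(0,1)$, $\dd=(1,1)$. Let $\tau^\zeta_m$ be the sum~(\ref{tau}) with $w_i$ replaced by $(1-\zeta s_i)w_i$.

\begin{theorem}\label{hirota}
For $K,L\ge0$,
\begin{align}
\tau^\zeta_m\tau_{m+\dd}-\tau^\zeta_{m+e_2}\tau_{m+e_1}&=\tau^\zeta_{m-\dd}\,\tau_{m+2\dd},\label{H1}\\
\tau^\zeta_m\tau_{m+\dd}-\tau^\zeta_{m+\dd}\,\tau_m&=\zeta\,\tau^\zeta_{m-e_1}\tau_{m+\dd+e_1}.\label{H2}
\end{align}
\end{theorem}

\begin{proof}
The first identity is immediate if $KL=0$, and the second if $K\le1$. In the other cases we may add atoms of small weight and use continuity. So assume that both measures have $N$ non-zero atoms, with $N$ large.

Consider matrices whose rows are indexed by $\lambda=s_1,\dots,s_N,1/r_1,\dots,1/r_N$. Let $B_j$ be the column $\lambda^j$. Let $A_j$ equal $c(\lambda)\lambda^j$ in the first $N$ rows, let $C_j$ equal $c(\lambda)\lambda^j$ in the last $N$ rows, and let both vanish elsewhere. Take three blocks of consecutive columns, of lengths $k$, $N-k+l$ and $N-l$, which begin with $A_{j_1}$, $B_{j_2}$ and $C_{j_3}$. In the Laplace expansion the first block takes a set $I$ of $s$-rows, and the third takes the complement of a set $J$ of $r$-rows. Each term is a product of three Vandermonde determinants. Use
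\[
|\Delta(s_{I^c})|=|\Delta(s)\Delta(s_I)|\Big/\prod_{i\in I}\prod_{i'\ne i}|s_i-s_{i'}|
\]
and the same formula for the points $1/r_j$. For a suitable function $c$, independent of the blocks, the determinant becomes
\[
\pm\,{\rm const}\cdot\prod s_i^{j_2}\prod r_i^{-j_3}\cdot\tau_{2k+a,2l+b},\qquad a=j_1-j_2,\quad b=j_3-j_2+k-2l .
\]
Denote the upper and lower ends of the blocks by $A^\pm,B^\pm,C^\pm$. The formulas for $a$ and $b$ give three moves.
\begin{itemize}
\item $K\to K+1$: add a column at $A^+$ and delete one at $X_K$, where $X_K=A^-$ for even $K$ and $X_K=B^-$ for odd $K$.
\item $L\to L+1$: delete a column at $C^-$ and add one at $Y_L$, where $Y_L=C^+$ for even $L$ and $Y_L=B^+$ for odd $L$.
\item $m\to m+2\dd$: add a column at $A^+$ and delete one at $C^-$.
\end{itemize}
Start from blocks that represent $m$. We apply the three-term Pl\"ucker relation to four columns, numbered $1$ to $4$, keeping the remaining columns fixed. The prefactors of the three products will be equal.

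For~(\ref{H1}), take the new column at $A^+$, the extreme columns at $X_K$ and $C^-$, and the new column at $Y_L$. Multiply all $A$-columns except column $1$ by $1-\zeta\lambda$. This does not change the determinants that contain column $1$. The pairs $23,14,24,13,34,12$ give the six factors in~(\ref{H1}), in the order written.

For~(\ref{H2}), take the top $A$-column, the same column times $1-\zeta\lambda$, the new column at $X_{K+1}$, and the extreme column at $Y_{L+1}$. Multiply all $A$-columns other than $1$ and $2$ by $1-\zeta\lambda$. The pairs $24,13,23,14,34,12$ give the six factors in~(\ref{H2}), the last one with the factor $\zeta$.

This proves the identities up to signs, which do not depend on the measures. Replace $r_j$ by $\delta r_j$ and let $\delta\to0$. Up to a power of $\delta$ that depends only on $L$,
\[
\tau_{K,L}=\tau_{K,0}\,\tau_{0,L}\big(1+\delta\,\Sigma_K\Sigma'_L+O(\delta^2)\big).
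\]
Here $\Sigma_K$ is the mean of $\sum_Is_i$ in the sum $\tau_{K,0}$, and $\Sigma'_L$ is the analogous mean for $\nu$. The differences $\Sigma_{K+1}-\Sigma_K$, $K\ge1$, are the coefficients of the Stieltjes continued fraction of $\mu$, so they are positive. The same holds for $\nu$. The two lowest orders in $\delta$, at $\zeta=0$, now fix the signs in~(\ref{H1}). The two lowest orders in $\zeta$, at $\delta=0$, fix those in~(\ref{H2}).
\end{proof}

Put $\theta_m=x_my_m$. By~(\ref{H1}) with $\zeta=0$,
\begin{equation}\label{theta}
\theta_m=\frac{\tau_{m-\dd}\tau_{m+2\dd}}{\tau_m\tau_{m+\dd}},\qquad
1-\theta_m=\frac{\tau_{m+e_1}\tau_{m+e_2}}{\tau_m\tau_{m+\dd}}.
\end{equation}
Substitution into~(\ref{xy-tau}) gives
\begin{equation}\label{lattice}
x_{m+e_2}=x_m\frac{1-\theta_{m-\dd}}{1-\theta_{m+\dd}},\qquad
y_{m+e_2}=y_{m+\dd}\frac{1-\theta_{m+2\dd}}{1-\theta_m}.
\end{equation}
So translation by $\dd$ is the shift $S$, and translation by $e_2$ is the map $T$. We denote by $T_e$ the map that corresponds to $e\in\Z^2$. Note that $x_m,y_m$ do not change if $\mu$ or $\nu$ is multiplied by a constant, or if $\tau_m$ is multiplied by a $2\Z^2$-periodic function.

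For $P_m=\tau^\zeta_m/\tau_m$, Theorem~\ref{hirota} gives a Lax pair with spectral parameter $\zeta$:
\begin{equation}\label{lax}
(1-\theta_m)P_{m+e_2}=P_m-\theta_mP_{m-\dd},\qquad
P_{m+\dd}=P_m-\zeta x_mP_{m-\dd}+\zeta x_m\theta_{m-\dd}P_{m-2\dd}.
\end{equation}
The roles of $\mu$ and $\nu$ can be exchanged. Along the diagonal $K=L+1$ this gives the same recurrence with $z_j$ replaced by $z_{j+1}$.

\begin{definition}\label{def-q}
Define power series $R_j(\zeta)$, and polynomials $q_{\alpha,j}$ in finitely many corner coordinates, by
\[
R_j=1-\frac{\zeta z_j}{R_{j-2}}+\frac{\zeta z_jz_{j-1}z_{j-2}}{R_{j-2}R_{j-4}},\qquad
\log R_j=-\sum_{\alpha\ge1}q_{\alpha,j}\frac{\zeta^\alpha}{\alpha}.
\]
A \emph{conserved density} $q$ is a finite real linear combination of the $q_{\alpha,0}$ and $q_{\alpha,1}$.
\end{definition}

These are the local forms of Schwartz's monodromy invariants~\cite{s08}. Suppose that $\mu$ and $\nu$ have $N$ atoms each in $(0,1)$, and extend $z_2,\dots,z_{4N-1}$ by zeros. Then $R_{2i}=P_{i+1,i+1}/P_{i,i}$ and $P_{2N,2N}=\prod(1-\zeta s_i)$. We obtain the trace formulas
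\begin{equation}\label{trace}
\sum_{j\ \rm even}q_{\alpha,j}=\sum_i s_i^\alpha,\qquad \sum_{j\ \rm odd}q_{\alpha,j}=\sum_i r_i^\alpha .
\end{equation}

\section{Direct and inverse spectral transforms}

In this section we prove Theorem~\ref{th-spec}. Let $\mathcal M_{2k-1}$ consist of the probability measures with $k$ atoms in $(0,1)$. Let $\mathcal M_{2k}$ consist of those with an additional atom at $0$. On each of these spaces let $\varpi$ be the product of the forms $d\log s_i$, over the non-zero atoms, and of the forms $d\log(w_i/w_1)$, $i\ne1$. Put $F_\mu(\zeta)=\int d\mu(s)/(1-\zeta s)$.

\begin{lemma}\label{strip}
For $k\ge1$ the equation $1/F_\mu(\zeta)=1-\xi\zeta F_{\mu'}(\zeta)$ defines a bijection between $\mathcal M_k$ and the set of pairs $(\xi,\mu')$ with $\mu'\in\mathcal M_{k-1}$ and $0<\xi<1/F_{\mu'}(1)$. Up to sign, $\varpi(\mu)=d\log\xi\wedge\varpi(\mu')$.
\end{lemma}

\begin{proof}
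The bijection is the classical step of the Stieltjes continued fraction~\cite{st}. With $\lambda=1/\zeta$, write
\[
F_\mu=1+\sum\frac{a_i}{\lambda-s_i}=\prod\frac{\lambda-s'_i}{\lambda-s_i},\qquad \frac1{F_\mu}=1-\sum\frac{b_j}{\lambda-s_j'}.
\]
Here $s_i$ are the non-zero atoms of $\mu$, $a_i=w_is_i$, and $\sum b_j\delta_{s'_j}=\xi\mu'$. The derivatives $\partial\log a_i/\partial s'_j$ and $\partial\log b_j/\partial s_i$ equal $\mp1/(s_i-s'_j)$. Hence $\prod ds_i\,d\log a_i=\pm\prod ds'_j\,d\log b_j$. For even $k$ the weight of $\mu$ at $0$ is $\prod s'_i/s_i$, and division by $\prod s_j'$ gives the claim. The odd case follows by taking the residue along $s'_1=0$.
\end{proof}

\begin{lemma}\label{strip-tau}
If $K,L\ge0$ and $\lfloor L/2\rfloor\le\lfloor (K+1)/2\rfloor$, then
$\tau_{K+1,L}(\mu,\nu)=\xi^{\lfloor K/2\rfloor}\,\tau_{K,L}(\mu',F_\mu\nu)$.
\end{lemma}

\begin{proof}
Let $k=\lfloor(K+1)/2\rfloor$. We compare the sums over $I$ for fixed points $r_1,\dots,r_l$. We may take $l=k$, since the other cases follow by letting some $r_j$ tend to $0$. Put $F_i(r)=\int s^id\mu(s)/(1-sr)$, and define $F'_i$ in the same way from $\mu'$. By the Cauchy determinant and the Cauchy--Binet formula, the sum for $\tau_{2k+a,L}$ is $\det(F_{a+i}(r_j))_{0\le i<k}/\Delta(r)$.

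We have $F_1=\xi F_0F_0'$. Applying the operator $G\mapsto(G(r)-G(0))/r$ repeatedly, we find that $F_{i+1}/(\xi F_0)$ equals $F'_i$ plus a linear combination of $F_0',\dots,F'_{i-1}$. For $a=1$ the determinant is therefore $\xi^k\prod F_0(r_j)\det(F'_i(r_j))$, as required. For $a=0$ it is $\xi^{k-1}\prod F_0(r_j)$ times the determinant of the functions $1,F'_0,\dots,F'_{k-2}$. The Cauchy determinant with one node at $s=0$ identifies the latter with $\Delta(r)$ times the sum for $\tau_{2k-1,L}$ and $\mu'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-spec}]
Start from $(\mu_2,\nu_2)=(\mu,\nu)\in\mathcal M_{2N-1}^2$. For $2\le j<4N$ put
\[
(\mu_{j+1},\nu_{j+1})=(F_{\mu_j}\nu_j/Z_j,\ \mu_j'),\qquad Z_j=\iint\frac{d\mu_j(s)\,d\nu_j(r)}{1-sr},
\]
and let $\xi_j$ be the number produced from $\mu_j$ by Lemma~\ref{strip}. The algorithm ends with the pair $(\delta_0,\delta_0)$.

Write $t_{2i}=\tau_{i,i}$ and $t_{2i+1}=\tau_{i+1,i}$. Then~(\ref{xy-tau}) reads $z_j=t_{j+3}t_{j-2}/(t_{j+2}t_{j-1})$. By Lemma~\ref{strip-tau}, one step of the algorithm deletes the first term of the sequence $z_2,z_3,\dots$. The deleted term is $t_5/t_4=\xi_2Z_3$. Thus $z_j=\xi_jZ_{j+1}$ for all $j$.

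Put $f_j=F_{\mu_j}(1)$ and $g_j=F_{\nu_j}(1)/Z_j$, with $f_j=g_j=1$ for $j\ge4N$. The first relation in~(\ref{fg}) is the definition of $\xi_j$. For the second, use $\nu_j/Z_j=(1-\xi_jsF_{\nu_{j+1}}(s))\mu_{j+1}$ and
\[
\frac{s}{(1-s)(1-sr)}=\frac1{(1-s)(1-r)}-\frac1{(1-r)(1-sr)}.
\]
This gives $g_j=f_{j+1}-z_j(f_{j+1}g_{j+1}-f_{j+2})$, which is the second relation.

By Lemma~\ref{strip}, the pair $(\mu_j,\nu_j)$ is equivalent to the pair $(\mu_{j+1},\nu_{j+1})$ together with a number $z_j\in(0,1/g_{j+1})$. Lemma~\ref{closed} now gives the bijection. For fixed $\mu_j$, multiplication by $F_{\mu_j}$ preserves $\varpi(\nu_j)$. So each step splits off the factor $d\log z_j$ from the volume form. The last assertion follows from~(\ref{pent}) and~(\ref{lattice}).
\end{proof}

\section{The thermodynamic limit}

In the variables $p_j$ convexity imposes no constraint, and the Gibbs weight becomes
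\begin{equation}\label{weight}
\exp\Big(-\sum_i q\circ S^i\Big)\prod_j p_j^{\beta-1}f_j^{-\beta-1}\,dp_j .
\end{equation}
By Lemma~\ref{chain} in the Appendix, it defines a measure on $(0,\infty)^\Z$ that is invariant and mixing under $S$, and for which $\log p_j$ has all moments. Let $\M$ be its image under~(\ref{miura}).

\begin{proof}[Proof of Theorem~\ref{th-gibbs}]
A $2n$-periodic sequence $p$ gives a convex twisted $n$-gon whose monodromy fixes the flag at infinity. Let $\pi_0$ and $\pi_1$ be the products of the even and of the odd $p_j$ over a period. The monodromy has eigenvalues $1,\pi_0^{-1},(\pi_0\pi_1)^{-1}$. It acts on the tangent space to the flag variety with eigenvalues $\pi_0,\pi_1,\pi_0\pi_1$. Put $D=(1-\pi_0)(1-\pi_1)(1-\pi_0\pi_1)$.

The linearization of $\log p\mapsto\log z$ is a difference operator of order three with diagonal coefficients $1/f_j$. Its kernel consists of the variations of the flag. Its Floquet multipliers are therefore $\pi_0^{-1},\pi_1^{-1},(\pi_0\pi_1)^{-1}$, and its determinant on periodic sequences is $D/\prod f_j$. If $D\ne0$, the monodromy fixes six flags, so the polygon has at most six periodic preimages. At most one of these flags is attracting, that is, has $\pi_0,\pi_1<1$.

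Conversely, the vertices and sides of an infinite convex polygon converge, as $i\to+\infty$, to a boundary point of the convex hull and the one-sided tangent there. This line contains no vertex. Sending this flag to infinity, we obtain a convex graph with $\sum_{i>0}\ell_i=\sum_{i>0}\kappa_i=\infty$. For a twisted polygon the sequence $p$ is then periodic, and $\pi_0,\pi_1\le1$.

Let $\E_n$ be the expectation for the normalized $2n$-periodic measure~(\ref{weight}). We have shown that $\M_n$ is the image of the measure with density $D_+/\E_nD_+$, where $D_+=D\cdot1_{\{\pi_0,\pi_1<1\}}\le1$. We have also shown that $\E_nD_+\ge\E_n|D|/6$. Given the other variables, the density of $(\log p_0,\log p_1)$ has bounded logarithmic gradient, so it is bounded. Hence $\E_n|D|\ge c>0$. Thus the density $D_+/\E_nD_+$ is $S$-invariant and bounded uniformly in $n$. The law of large numbers in Lemma~\ref{chain} gives $\M_n\to\M$.

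It remains to check that $T$ preserves $\M_n$. By~(\ref{pent}), $T$ preserves $\prod x_iy_i$. Up to a renumbering of the $y_i$, it multiplies $x_i$ and divides $y_i$ by the same function of the $\theta_j$. So it preserves $\prod d\log x_i\,d\log y_i$. Finally, (\ref{lax}) gives
\[
\frac{R_{2i}\circ T}{R_{2i}}=\frac{Q_{i+1}}{Q_i},\qquad Q_i=\frac{1-\theta_i/R_{2i-2}}{1-\theta_i}.
\]
Each coefficient of this identity is a rational identity in the $z_j$. It holds on an open set by Theorem~\ref{th-spec}, and so it holds identically. The same applies to odd indices. Therefore $\sum q\circ S^i$ is conserved.
\end{proof}

We shall use a second approximation of $\M$. Let $\Lambda_N$ be the probability measure on convex closed $(2N+3)$-gons proportional to
\[
\exp\Big(-\sum_i q\circ S^i\Big)\prod_{i=1}^{2N-1}\theta_i^{\,\beta(1-i/2N)}\,\frac{dx_i\,dy_i}{x_iy_i},
\]
where $z$ is extended by zeros as in~(\ref{trace}). By Lemmas~\ref{closed} and~\ref{chain}, the law of the coordinates near a vertex $i\in[\sqrt N,2\sqrt N]$ tends to $\M$.

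Call the $2N$ atoms \emph{particles}, of the first type for $\mu$ and of the second type for $\nu$. We number them in random order within each type. Particle $i$ has a position $\sigma_i$ in the disjoint union $\mathcal I$ of two copies of $(0,1)$, and a weight $e^{u_i}$. The $u_i$ are defined up to one additive constant for each type. By~(\ref{theta}),
\[
\prod_i\theta_i^{2N-i}=\tau_{2N,2N}\,\tau_{2N+1,2N+1}\,\tau_{2,2}^{-2N}.
\]
Put $\varepsilon=\beta/N$. Theorem~\ref{th-spec} and~(\ref{trace}) show that $\Lambda_N$ is proportional to
\begin{equation}\label{gas}
\tau_{2,2}^{-\beta}\,e^{-\sum v(\sigma_i)}
\left(\prod_i e^{u_i}\sigma_i^{1/2}\cdot\frac{\Delta(s)^2\Delta(r)^2}{\prod_{i,j}(1-s_ir_j)}\right)^{\varepsilon}\varpi(\mu)\,\varpi(\nu),
\end{equation}
where $v$ is a polynomial on each copy of $(0,1)$.

\begin{lemma}\label{wegner}
Given all other variables, $u_i$ has a unimodal density bounded by $\varepsilon$.
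\end{lemma}

\begin{proof}
The density $\phi(u)$ is proportional to $e^{\varepsilon u}(A+Be^u)^{-\beta}$ with $A,B>0$. It is log-concave, and $\phi(u-t)\ge e^{-\varepsilon t}\phi(u)$ for $t\ge0$. Integrate over $t$.
\end{proof}

\section{The motion of solitons}

\subsection{The limiting space.}

Each term of $\tau_m$ corresponds to a set of particles. Let $\G_m$ be the probability measure on such sets that is proportional to these terms. Its most probable set $I_m$ is almost surely unique. Let $\eta_i(m)$ be the $\G_m$-probability that particle $i$ is present. Write $\tau_m=\tau_m^{\out}+e^{u_i}\tau_m^{\inn}$, according to the presence of $i$. Then
\[
h_i(m):=\log\frac{\eta_i(m)}{1-\eta_i(m)}=u_i+\log\frac{\tau^{\inn}_m}{\tau^{\out}_m}.
\]
In particular, the differences $h_i(m')-h_i(m)$ do not depend on $u_i$. If $c_i\ge0$ does not depend on $u_i$ and $A\ge0$, then Lemma~\ref{wegner} gives
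\begin{equation}\label{average}
\E\sum_ic_iA(h_i(m))\le\varepsilon\sum_i\E c_i\int_\R A(h)\,dh .
\end{equation}

Let $\Omega_N$ consist of the points $\omega=(\sigma,u,m,\star)$. Here $(\sigma,u)$ has law $\Lambda_N$, and $\star$ is an independent uniformly chosen particle. The base point $m=(i,i+t)$ is independent and uniform in the box $\sqrt N\le i\le2\sqrt N$, $0\le t\le t_N$, where $t_N\to\infty$ slowly. Let $z(\omega)$ be the sequence $(x_{m+j\dd},y_{m+j\dd})_j$. By Theorems~\ref{th-spec} and~\ref{th-gibbs}, its law tends to $\M$ if $t_N$ grows slowly enough.

To take all limits at once, we let $(\Omega,\PP)$ be the ultraproduct of the spaces $\Omega_N$, with its Loeb measure~\cite{loeb}. A sequence of measurable functions on the $\Omega_N$ defines a function on $\Omega$ with values in $[-\infty,\infty]$, namely its limit along the ultrafilter. The words \emph{finite}, \emph{zero} and \emph{positive} will refer to this limit. We use three standard facts.
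\begin{itemize}
\item Fatou's inequality holds, with equality for bounded functions.
\item A uniform bound on densities, or on relative entropies, gives absolute continuity in the limit.
\item Suppose that a null set belongs to the $\sigma$-algebra generated by the ultraproduct of some algebras $\mathcal A_N$. Then it is covered by ultraproducts of sets from $\mathcal A_N$ of arbitrarily small measure.
\end{itemize}

Translations of $m$ define a measure-preserving action of $\Z^2$ on $\Omega$. The map $z:\Omega\to\X$ sends $\PP$ to $\M$, and translation by $e$ to $T_e$. By Lemma~\ref{positions}, $\sigma_\star$ lies in $\mathcal I$ almost surely, and its law $\rho$ has a locally bounded density. Since $\sum\eta_i=O(\sqrt N)$, we have $\eta_\star(m)=0$ almost surely.

Put $b_i=\eta_i(1-\eta_i)$. By~(\ref{average}), $\sum b_i^\delta$ is almost surely finite for each $\delta>0$. The entropy of $\G_m$ is at most $C\sum b_i^{1/2}$, and therefore
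\begin{equation}\label{ground}
\G_m(I_m)>0\quad\text{almost surely.}
\end{equation}
For any set $I$ and any numbers $c_i\ge0$, Markov's inequality gives
\begin{equation}\label{markov}
\G_m(I)\sum_i c_i\,|1_I(i)-\eta_i|\le2\sum_ic_ib_i .
\end{equation}

\begin{definition}
A particle $i$ of $\omega\in\Omega$ is \emph{visible} if $h_i(m+e)$ is finite for some $e\in\Z^2$.
\end{definition}

\begin{lemma}\label{transfer}
Almost every $\omega$ has visible particles of both types. Consider a property of $\omega$ that is measurable with respect to functions not depending on $u_\star$. If it holds almost surely, then for almost every $\omega$ it holds with any visible particle in the role of $\star$.
\end{lemma}

\begin{proof}
Cover the exceptional set by a set of measure $\delta$ that does not depend on $u_\star$. By~(\ref{average}), the expected number of particles in this set with $|h_i(m+e)|\le H$ is at most $4\beta H\delta$. This proves the second claim.

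For each type, $\sum(\eta_i(m+2\dd)-\eta_i(m))=1$. By Lemma~\ref{harnack}, the sum of $b_i$ over that type is then positive. By~(\ref{average}), the terms with $|h_i|>H$ contribute $O(e^{-H})$ in expectation. This proves the first claim.
\end{proof}

\subsection{Changing the weights.}

A \emph{tilt} is a vector $\psi=(\psi_i)$ that depends only on $\sigma$ and $\star$. We write $\omega+\psi$ for the point with $u$ replaced by $u+\psi$, and we mark the objects attached to it by the superscript $\psi$. Let $\|\psi\|^2$ be the limit of $\frac1{2N}\sum\E\psi_i^2$. A tilt is \emph{simple} if $\psi_i=\psi(\sigma_i)$, where the function $\psi$ is $C^1$ up to the ends of $\mathcal I$ and is selected by $\sigma_\star$ from a fixed finite list. A tilt is \emph{admissible} if it is a $\|\cdot\|$-limit of simple tilts.

The main example comes from the interaction
\[
\varphi(\sigma,\sigma')=\begin{cases}2\log|\sigma-\sigma'|&\text{for equal types,}\\ -\log(1-\sigma\sigma')&\text{for different types.}\end{cases}
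\]
Put $\varphi_i=\varphi(\sigma_\star,\sigma_i)$ for $i\ne\star$, and $\varphi_\star=0$. By Lemma~\ref{positions}, this tilt becomes admissible after it is cut off to the event that $\sigma_\star$ lies in a compact subset of $\mathcal I$. Almost sure statements about admissible tilts therefore apply to $\varphi$. If $\star$ is of the first type, then by~(\ref{tau})
\begin{equation}\label{in-out}
\tau^{\inn}_m=\sigma_\star^{\,a}\,\tau^{\varphi,\out}_{m-2e_1},
\end{equation}
where $a$ is the parity of $K$. From now on ``in'' and ``out'' refer to $\star$. We give the arguments for the first type; the second is symmetric.

\begin{lemma}\label{tilt}
Let $\psi$ be admissible, and put $Y_\psi(m)=\sum\psi_i\eta_i(m)$.
\begin{enumerate}
\item[(a)] The law of $\omega+\psi$ is absolutely continuous with respect to $\PP$, and $z(\omega+\psi)$ has law $\M$.
\item[(b)] Almost surely, $\G_m^\psi$ is absolutely continuous with respect to $\G_m$ in the limit.
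\item[(c)] Almost surely, $|I_m^\psi\,\triangle\, I_m|$ and $\log(\tau_m^\psi/\tau_m)-Y_\psi(m)$ are finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Translation of $u$ by a vector with entries in $[-c,c]$ changes the density~(\ref{gas}) by a factor of at most $e^{4\beta c}$. This settles simple tilts. Change the weights one at a time and use Lemma~\ref{wegner}: the laws of $\omega+\psi$ and $\omega+\psi'$ are at total variation distance $O(\|\psi-\psi'\|)$. So absolute continuity passes to the limit. The law of $z(\omega+\psi)$ is $S$-invariant and absolutely continuous with respect to the ergodic measure $\M$. Hence it equals $\M$.

(b) The sum of the two relative entropies of $\G_m^\psi$ and $\G_m$ is $\sum\psi_i(\eta_i^\psi-\eta_i)$. For a simple tilt it is bounded, by Lemma~\ref{rigid} and summation by parts. Next, adding $c$ to $u_i$ changes $\G_m$ in total variation by the increment of $\eta_i$. The integral of this increment over $u_i$ is $|c|$. So the expected distance between $\G_m^\psi$ and $\G_m^{\psi'}$ is at most $2\beta\|\psi-\psi'\|$, and the singular part of $\G_m^\psi$ has expected mass zero.

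(c) Let $I=I_m^\psi$. By (a) and~(\ref{ground}), $\G_m^\psi(I)>0$. By (b), $\G_m(I)>0$. Now~(\ref{markov}), applied to $I$ and to $I_m$, proves the first claim. Moreover,
\[
\log(\tau_m^\psi/\tau_m)=\sum_{i\in I}\psi_i+\log\G_m(I)-\log\G^\psi_m(I).
\]
The sum $\sum|\psi_i|b_i$ is finite by~(\ref{average}), so~(\ref{markov}) proves the second claim.
\end{proof}

By (b), $\eta_\star^\varphi=0$ almost surely. So the conditioning on ``out'' in~(\ref{in-out}) has no effect in the limit, and (c) yields
\begin{equation}\label{thouless}
h_\star(m)=u_\star+Y_\varphi(m-2e_1)-\lambda(m)+\text{(a finite function on $\Omega$)},\qquad
\lambda(m)=\log\frac{\tau_m}{\tau_{m-2e_1}}.
\end{equation}
By~(\ref{xy-tau}) and~(\ref{theta}), each increment of $\lambda$ is a linear combination of finitely many values of $\log x$ and $\log(1-\theta)$.

\begin{lemma}\label{parity}
Almost surely, $h_\star(m+e)-h_\star(m)$ is finite for all $e\in\Z^2$.
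\end{lemma}

\begin{proof}
For $e\in2\Z^2$ this is Lemma~\ref{harnack}. It remains to treat a step $m\to m+e$ that changes an even coordinate to the next odd one. By~(\ref{thouless}) we must bound the increment of $Y_\varphi$ over such a step. We may replace $\eta_i$ by $\eta_i^{\out}$, because $|\eta_i-\eta_i^{\out}|\le b_i/(1-\eta_\star)$.

The step multiplies the weights of one type by $\sigma_i$. By Lemma~\ref{rigid}, on each interval the signed measure $\sum(\eta_i^{\out}(m+e)-\eta_i^{\out}(m))\delta_{\sigma_i}$ has total mass zero and a distribution function bounded by $1$. This measure does not depend on $\sigma_\star$. As a function of $\sigma_\star$, the increment is thus the Hilbert transform of a bounded function on $(0,1)$ plus a locally bounded term. It is bounded in $L^2$ on compact sets, and Lemma~\ref{positions} completes the proof.
\end{proof}

\subsection{Velocities.}

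\begin{prop}\label{velocity}
Let $0\ne e\in2\Z^2$. There is a continuous function $\gamma_e$ on $\mathcal I$, non-zero Lebesgue almost everywhere, such that almost surely
\[
\lim_{t\to\pm\infty}\frac{h_\star(m+te)-h_\star(m)}{t}=\gamma_e(\sigma_\star).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{harnack}, $|h_i(m+e)-h_i(m)|\le\Phi_e$ for all $i$. By~(\ref{miura}) and the invariance of $\M$, $\Phi_e\in L^2(\PP)$. So the limit exists almost surely and in $L^2$, by the ergodic theorem.

First we construct the currents. The integral of $|\eta_i(m+e)-\eta_i(m)|$ over $u_i$ equals $|h_i(m+e)-h_i(m)|$. Apply Lemma~\ref{wegner} to the particles for which the latter number is at most $H$. On the event $\Phi_e\le H$ these are all the particles. Letting $N\to\infty$ and then $H\to\infty$, we get
\begin{equation}\label{current}
\E|Y_\psi(m+e)-Y_\psi(m)|\le2\beta\,\|\psi\|\,\|\Phi_e\|_{L^2}
\end{equation}
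for every tilt. If $\psi_i=\psi(\sigma_i)$ for one function $\psi$, continuous up to the ends, the same argument gives
\begin{equation}\label{current2}
\E|Y_\psi(m+te)-Y_\psi(m)|\le2\beta\,\E\big(|\psi(\sigma_\star)|\,|h_\star(m+te)-h_\star(m)|\big).
\end{equation}
By~(\ref{current}), the limit $J(\psi)=\lim(Y_\psi(m+te)-Y_\psi(m))/t$ exists. It is linear in $\psi$, invariant under $2\Z^2$, and satisfies $\E|J(\psi)|\le C\|\psi\|$.

We claim that $J(\psi)$ is not random if $\psi$ is a polynomial on each interval. For the indicators of the two intervals, $J$ equals the two coordinates of $e/2$. Now let $\psi=s^\alpha$ on the first interval and $\psi=0$ on the second. The function $P_m$ is the $\G_m$-mean of $\prod_I(1-\zeta s_i)$. So the coefficient of $\zeta^\alpha$ in $\log P_m$ is $-Y_\psi(m)/\alpha$ plus a polynomial in centered moments of power sums. These moments are finite, because the sums $\sum b_i^\delta$ are finite. A finite function on $\Omega$, translated by $te$ and divided by $t$, tends to zero in probability. On the other hand, by~(\ref{lax}) the coefficients of $\log(P_{m+te}/P_m)$ are functions of $z(\omega)$. Hence $J(\psi)$ is an $S^2$-invariant function of $z(\omega)$, that is, a constant. The second interval is treated in the same way.

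It follows that $J(\psi)=\int\psi\,dj$, where the signed measure $j$ has a density in $L^2(\rho)$. Also $j\ne0$, because $e\ne0$. Approximating $\varphi$ by simple tilts, we get $J(\varphi)=\int\varphi(\sigma_\star,\cdot)\,dj$. The mean increment of $\lambda$ along $e$ is again an $S^2$-invariant function of $z(\omega)$. So~(\ref{thouless}) shows that the limit in the proposition equals $\gamma_e(\sigma_\star)$, where
\begin{equation}\label{dress}
\gamma_e(\sigma)=c+\int\varphi(\sigma,\sigma')\,dj(\sigma')
\end{equation}
and the constant $c$ depends only on the type and on $e$. Dividing~(\ref{current2}) by $t$, we obtain a second relation,
\begin{equation}\label{flux}
|j|\le2\beta\,|\gamma_e|\,\rho .
\end{equation}

The Lebesgue density of $j$ is locally in $L^2$. By~(\ref{dress}), $\gamma_e$ is locally in $H^1$, and in particular continuous. Consider the function
\[
\mathcal C(\zeta)=2\int\frac{dj(s)}{\zeta-s}+\int\frac{r\,dj(r)}{1-\zeta r},\qquad {\rm Im}\,\zeta>0,
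\]
where the integrals are over the first and the second interval. At almost every point of the first interval its non-tangential limit is $\gamma_e'(s)-2\pi\sqrt{-1}\,dj/ds$. Almost everywhere on the set $\{\gamma_e=0\}$ both terms vanish, the second one by~(\ref{flux}). If this set had positive measure, the Luzin--Privalov theorem~\cite{koo} would give $\mathcal C\equiv0$. But $\mathcal C$ is the Cauchy transform of a non-zero real measure on $(0,1)\cup(1,\infty)$. This is a contradiction. The second interval is symmetric.
\end{proof}

Lemma~\ref{parity} and Proposition~\ref{velocity} do not involve $u_\star$. Together with Lemma~\ref{transfer} they give the following.

\begin{prop}\label{escape}
Let $0\ne e\in2\Z^2$. For almost every $\omega$, every visible particle $i$ and every $e'\in\Z^2$,
\[
h_i(m+e'+te)/t\to\gamma_e(\sigma_i)\ne0\qquad\text{as }t\to\pm\infty .
\]
\end{prop}

\section{The Kolmogorov property}

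In this section we prove Theorem~\ref{th-K}. An automorphism is Kolmogorov exactly when its Pinsker algebra, that is, its largest factor of zero entropy, is trivial. This algebra does not change under passage to the square. So we fix $0\ne e\in2\Z^2$ and denote by $\Pi$ the Pinsker algebra of $T_e$. It is invariant under all the maps $T_{e'}$. Choose a countable family $\mathcal F$ of Borel indicator functions that generates $\Pi$ modulo null sets and is invariant under these maps.

Call two polygons $z,z'$ \emph{asymptotic} if every coordinate of $T_e^tz-T_e^tz'$ decays exponentially as $t\to+\infty$, or if this holds as $t\to-\infty$. By Lemma~\ref{pinsker}, there is a Borel set $\X_0$ of full measure such that
\begin{equation}\label{hopf}
\chi(z)=\chi(z')\quad\text{for all }\chi\in\mathcal F\text{ and all asymptotic }z,z'\in\X_0 .
\end{equation}
We write $\chi(\omega)$ for $\chi(z(\omega))$.

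\begin{prop}\label{flow}
If $\chi\in\mathcal F$ and $\psi$ is admissible, then $\chi(\omega+\psi)=\chi(\omega)$ almost surely.
\end{prop}

\begin{proof}
\emph{Step 1: reduction.} Let $A$ be a polynomial in finitely many corner coordinates. As a function of one weight $e^{u_i}$, it is bounded and rational of bounded degree. So its total variation in $u_i$ is at most a constant $C_A$. Lemma~\ref{wegner} gives
\[
\E|A(\omega+\psi)-A(\omega+\psi')|\le2\beta C_A\|\psi-\psi'\| .
\]
Such polynomials are dense in $L^1(\M)$. By Lemma~\ref{tilt}(a), the admissible tilts for which the proposition holds therefore form a closed subgroup. The two open sets $\{\pm\gamma_{2\dd}>0\}$ together have full $\rho$-measure. Hence it suffices to treat $\psi_i=\psi(\sigma_i)$, where $\psi\ge0$ is smooth and has compact support in one of these sets. Assume that $\gamma_{2\dd}>0$ on the support, and put $m_\pm=m\pm2t\dd$ for a fixed integer $t>0$. In the other case, exchange $m_+$ and $m_-$.

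\emph{Step 2: two cut-off tilts.} Define
\[
\Theta_-\omega=\omega+\psi\,1_{I_{m_-}},\qquad \Theta_+\omega=\omega-\psi\,(1-1_{I_{m_+}}).
\]
The first map raises weights inside the most probable set at $m_-$. The second lowers weights outside the most probable set at $m_+$. Neither changes the set in question, so both maps are injective. For fixed $\sigma$ and $m$ they are piecewise translations by bounded vectors. Hence they send $\PP$ to measures bounded by $C\PP$, where $C$ \emph{does not depend on $t$}. The same is true with $\psi$ replaced by $c\psi$, $0\le c\le1$.

Put $\omega_1=\Theta_-\omega$ and $\omega_2=\Theta_+(\omega+\psi)$. Their weights differ only on the set $D=I_{m_-}\triangle\, I^\psi_{m_+}$, where they differ by bounded factors $c_i$. By Lemma~\ref{harnack}, the sum $\sum|\eta_i(m_+)-\eta_i(m_-)|$ is finite. So (\ref{ground}), (\ref{markov}) and Lemma~\ref{tilt}(c) show that $D$ is almost surely finite.

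The ratio $\tau_{m'}(\omega_2)/\tau_{m'}(\omega_1)$ is the mean of $\prod_{i\in D\cap I}c_i$ for the measure $\G_{m'}$ of $\omega_1$. If $i\in D$ is visible in $\omega_1$, then by Proposition~\ref{escape}, $\eta_i$ tends exponentially to $0$ or to $1$ in the direction $e$. If $i$ is not visible, then $\eta_i$ takes only the values $0$ and $1$, and it is $2\Z^2$-periodic by Lemma~\ref{harnack}. So the ratio tends exponentially to a positive $2\Z^2$-periodic function. Such a factor cancels in~(\ref{xy-tau}). Thus $z(\omega_1)$ and $z(\omega_2)$ are asymptotic, and~(\ref{hopf}) gives
\begin{equation}\label{equal}
\chi(\omega_1)=\chi(\omega_2)\quad\text{almost surely.}
\end{equation}

\emph{Step 3: distant cuts have little effect.} We claim that for each polynomial $A$,
\begin{equation}\label{far}
\E|A(\Theta_\pm\omega)-A(\omega)|\to0\qquad\text{as }t\to\infty .
\end{equation}
Consider $\Theta_-$, and work at finite $N$. Differentiate along the path $c\psi$ and use the density bound of Step~2. The expectation is then at most
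\[
C\,\E\sum_{i\in I_{m_-}}\psi_i\,|\partial A/\partial u_i| .
\]
Given the other variables, $i\in I_{m_-}$ means that $u_i$ exceeds a threshold. Let $\bar h_i$ be the value of $h_i$ at this threshold. By~(\ref{xy-tau}), $|\partial A/\partial u_i|\le C\sum_{m'}(1-\eta_i(m'))$, where $m'$ runs over a fixed finite neighborhood of $m$. Integrate over $u_i$, and use also the bound on the total variation. This leaves the bound
\begin{equation}\label{last}
C\,\E\Big[\psi(\sigma_\star)\min\Big(1,\sum_{m'}e^{-\bar h_\star(m')}\Big)\Big].
\end{equation}
At the threshold, the largest terms of $\tau_{m_-}$ with and without $\star$ are equal. Therefore
\[
\bar h_\star(m_-)=\log\max\G^{\out}_{m_-}-\log\max\G^{\inn}_{m_-},
\]
where $\G^{\out}$ and $\G^{\inn}$ are the two conditional measures. In the limit they have the same maxima as $\G_{m_-}$ and $\G^\varphi_{m_--2e_1}$ (with $e_2$ in place of $e_1$ for the second type). So $\bar h_\star(m_-)$ is finite by~(\ref{ground}) and Lemma~\ref{tilt}(a), and its law does not depend on $t$. By Lemma~\ref{parity} and Proposition~\ref{velocity}, $\bar h_\star(m')-\bar h_\star(m_-)\to+\infty$ wherever $\psi(\sigma_\star)\ne0$. Hence~(\ref{last}) tends to zero. For $\Theta_+$ the argument is the same, with $\eta_i$ in place of $1-\eta_i$ and $-h_i$ in place of $h_i$.

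\emph{Step 4: conclusion.} The laws of $\omega+\psi$, $\omega_1$ and $\omega_2$ are bounded by $C\PP$, uniformly in $t$. So~(\ref{equal}) and~(\ref{far}) give $\E|\chi(\omega+\psi)-\chi(\omega)|\le C\|\chi-A\|_{L^1(\M)}$, with $C$ independent of $A$. The right-hand side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-K}]
Let $z^{\inn}$ and $z^{\out}$ be the sequences obtained by substituting $\tau^{\inn}$ and $\tau^{\out}$ into~(\ref{xy-tau}). They do not depend on $u_\star$. Suppose that $\star$ is of the first type. Since $\eta_\star=\eta^\varphi_\star=0$, formula~(\ref{in-out}) shows that almost surely
\[
z^{\out}=z(\omega),\qquad z^{\inn}=T_{-2e_1}z(\omega+\varphi).
\]
By Lemma~\ref{tilt}(a) and Proposition~\ref{flow}, almost surely
\begin{equation}\label{final}
z^{\inn},z^{\out}\in\X_0\qquad\text{and}\qquad\chi(z^{\inn})=\chi(T_{-2e_1}z^{\out})\ \text{ for all }\chi\in\mathcal F .
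\end{equation}

Let $W$ be the set of $z\in\X$ such that $\chi(T_{-2e_1}z)=\chi(z)$ for all $\chi\in\mathcal F$. It is $S$-invariant, so $\M(W)$ is $0$ or $1$. Suppose that $\M(W)=0$. Then $z^{\out}\notin W$ almost surely. By Lemma~\ref{transfer}, almost every $\omega$ has a visible particle of the first type for which both~(\ref{final}) and $z^{\out}\notin W$ hold. For this particle $i$,
\[
\tau=\tau^{\out}(1+e^{h_i})=e^{u_i}\tau^{\inn}(1+e^{-h_i}).
\]
By Proposition~\ref{escape}, $z(\omega)$ is asymptotic to $z^{\out}$ in one direction of time and to $z^{\inn}$ in the other. Since $z(\omega)\in\X_0$ almost surely, (\ref{hopf}) gives $\chi(z^{\out})=\chi(z^{\inn})$ for all $\chi\in\mathcal F$. With~(\ref{final}) this means that $z^{\out}\in W$, a contradiction.

Thus $T_{2e_1}$ acts trivially on $\Pi$. Particles of the second type show that $T_{2e_2}$ does too. Their product is $S^2$, which is ergodic by Theorem~\ref{th-gibbs}. Therefore $\Pi$ is trivial.
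\end{proof}

The Corollary follows from Theorem~\ref{th-gibbs} and the standard properties of Kolmogorov automorphisms~\cite{cfs}.

\section{Appendix}

Here we prove the five auxiliary lemmas used above.

\begin{lemma}\label{chain}
There is an $S$-invariant mixing probability measure on $(0,\infty)^\Z$, for which $\log p_j$ has all moments, with the following properties.
\begin{enumerate}
\item[(a)] Take the weight~(\ref{weight}) on an interval of indices, with arbitrary fixed values of $p$ outside it. Replace $\beta$ in the exponents of $p_j$ and $f_j$ by numbers $\beta_j$ and $\beta'_j$. Let these numbers tend to $\beta$, and then let the interval exhaust $\Z$. The law of each finite block converges to that of the measure, uniformly in the outside values.
\item[(b)] Under the $2n$-periodic weight~(\ref{weight}), the average of a bounded local function over the $n$ shifts converges in probability to its mean for this measure.
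\end{enumerate}
\end{lemma}

\begin{proof}
Put $k_j(p,p')=p^{\beta_j-1}(1+p+pp')^{-\beta_j'-1}$. The substitution $t=p(1+p')$ shows that both $\int_0^\infty k_j\,dp$ and $\int_0^1k_j\,dp$ are comparable with $(1+p')^{-\beta_j}$. Moreover $k_j(p,p')\le k_j(p,0)$, and the reverse inequality holds up to a constant for $p'\le1$. Hence
\[
\int k_j(p,p')\,k_{j+1}(p',p'')\,dp'\asymp k_j(p,0)\,(1+p'')^{-\beta_{j+1}},
\]
uniformly for exponents near $\beta$.

The function $q$ is bounded and depends on finitely many $p_j$. Group the variables into blocks longer than its range. The two-step transfer kernel between blocks is then comparable with the product of a function of the first block and a function of the last. By Birkhoff's theorem~\cite{bir}, it contracts Hilbert's projective metric by a uniform factor. So boundary conditions are forgotten at a uniform exponential rate. This gives the limiting measure, its mixing, and (b). For a fixed interval and fixed outside values the law is continuous in the exponents, which gives (a). The density of $p_j$ is at most $Cp^{\beta-1}(1+p)^{-\beta-1}$, so $\log p_j$ has all moments.
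\end{proof}

\begin{lemma}\label{positions}
Under $\Lambda_N$, the conditional density of $\sigma_i$, given all other variables, is bounded on compact subsets of $\mathcal I$ uniformly in $N$. Moreover, $\limsup_N\Lambda_N(\sigma_i\notin[\delta,1-\delta])\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
When $s_i$ varies in $[\delta,1-\delta]$, all factors in~(\ref{gas}) except $\prod_{j\ne i}|s_i-s_j|^{2\varepsilon}$ change by a bounded ratio. This product is at most $1$, and its integral over the interval is bounded below by Jensen's inequality. The first claim follows.

Normalize $\mu$ and $\nu$ to have mass $1$, so that $\tau_{2,2}\ge1$. Normalize the factors $\prod w_i^{\varepsilon}\,d\log w$ in~(\ref{gas}) to Dirichlet probability measures. Restricting the positions to $[1/4,1/2]$ and using Jensen's inequality, we see that the total mass of~(\ref{gas}) is at least $C^{-N}$. The kernel $1/(1-sr)$ is positive definite, so the Cauchy determinant satisfies
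\[
\frac{|\Delta(s)\Delta(r)|}{\prod(1-s_ir_j)}\le\prod_i(1-\sigma_i^2)^{-1/2}.
\]
Therefore the density of the positions is at most $C^N|\Delta(s)\Delta(r)|^{\varepsilon}\prod\sigma_i^{\varepsilon/2-1}(1-\sigma_i)^{-\varepsilon/2}$. By Selberg's formula,
\[
\int_{(0,1)^N}|\Delta(s)|^{\varepsilon/2}\prod s_i^{\varepsilon/2-1}(1-s_i)^{-\varepsilon/2}\,ds\le C^N\prod_{j=1}^N\frac Nj\le C_1^N .
\]
If $\kappa N$ of the points $s_i$ lie in an interval of length $\delta$, the remaining factor $|\Delta(s)|^{\varepsilon/2}$ is at most $\delta^{c\kappa^2N}$. For fixed $\kappa>0$ and small $\delta$, this event has probability tending to zero. The same holds for the $r_j$.
\end{proof}

\begin{lemma}\label{harnack}
Let $e\in2\Z^2$, and let $m$ be far from the boundary of the square $[0,2N]^2$. Then $|h_i(m+e)-h_i(m)|\le\Phi_e$ for all $i$, where
\[
\Phi_e=C+C\sum_{|m'-m|\le C}\big|\log\big(\theta_{m'}(1-\theta_{m'})\big)\big|
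\]
and $C$ depends only on $e$.
\end{lemma}

\begin{proof}
Write $\eta_m=\eta_i(m)$. Multiplying the weight of $i$ by $1+c$ multiplies $\tau_m$ by $1+c\eta_m$. The coefficients of $c$ and $c^2$ in~(\ref{H1}), at $\zeta=0$, give
\begin{align*}
\theta_m(\eta_{m-\dd}+\eta_{m+2\dd})+(1-\theta_m)(\eta_{m+e_1}+\eta_{m+e_2})&=\eta_m+\eta_{m+\dd},\\
\theta_m\,\eta_{m-\dd}\,\eta_{m+2\dd}+(1-\theta_m)\,\eta_{m+e_1}\eta_{m+e_2}&=\eta_m\,\eta_{m+\dd}.
\end{align*}
The function $1-\eta$ satisfies the same relations, and their form is preserved by $m\to-m$. Write $\lesssim$ and $\asymp$ for inequalities up to factors $e^{\Phi}$, with $\Phi$ of the stated form. It suffices to prove that $\eta_{m+e_1}\lesssim\eta_{m-e_1}$; the case of $e_2$ is the same.

Put $M_m=\max(\eta_m,\eta_{m+\dd})$ and $\pi_m=\eta_m\eta_{m+\dd}$. By the linear relation, the values of $M$ at neighboring points are comparable. If $\eta_m\ge\eta_{m-\dd}$, then $\eta_{m+2\dd}\lesssim M_{m-\dd}=\eta_m$. Otherwise $\eta_{m+\dd}\lesssim\eta_{m-\dd}$, and the quadratic relation again gives $\eta_{m+2\dd}\lesssim\eta_m$. By symmetry, $\pi_{m+\dd}\asymp\pi_m$.

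For one of the points $m'=m$, $m+\dd$ we have $\eta_{m'+e_2}=M_{m+e_2}$. The quadratic relation at $m'$ gives $\eta_{m'+e_1}\lesssim\pi_m/M_m$, so $\pi_{m+e_1}\lesssim\pi_m$. Likewise $\pi_{m+e_2}\lesssim\pi_m$. Since $e_1+e_2=\dd$, the values of $\pi$ at neighboring points are comparable. Finally,
\[
\eta_{m+e_1}\eta_{m+e_2}\lesssim\pi_m\asymp\pi_{m-e_1}=\eta_{m-e_1}\eta_{m+e_2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{rigid}
Let $\psi\in C^1(\mathcal I)$ satisfy $|\psi'(\sigma)|\le M/\sigma$ for an integer $M\ge1$. Then, for any measures $\mu,\nu$, each type, and each $t$,
\[
\Big|\sum_{\sigma_i\le t}\big(\eta_i^\psi(m)-\eta_i(m)\big)\Big|\le M,
\]
where the sum is over the particles of that type.
\end{lemma}

\begin{proof}
Let $s_1<\dots<s_k$ and $r_1<\dots<r_l$ now denote a sample from $\G_m$, and let $s',r'$ denote a sample from $\G^\psi_m$. We couple them so that $s'_i\le s_{i+M}$ and $r'_j\le r_{j+M}$ whenever both sides are defined. This gives one of the two inequalities. The other follows by exchanging the two measures and replacing $\psi$ by $-\psi$.

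We use Holley's method~\cite{hol}. Run two Markov chains that resample each coordinate from its conditional law at rate one. Update the paired coordinates simultaneously. Both chains are irreducible, and the inequalities hold if the primed chain starts from its lowest state. It remains to show that an update can preserve them.

Consider the pair $(s_i',s_{i+M})$. Each end of the interval allowed for $s'_i$ is at most the corresponding end for $s_{i+M}$. So it suffices to show that, on the common part, the ratio of the unprimed conditional weight to the primed one is non-decreasing in the position $t$. The weights of the atoms cancel. In the logarithmic derivative of the ratio, each pair of the other coordinates contributes
\[
\frac2{t-s_{j+M}}-\frac2{t-s'_j}\ge0\qquad\text{or}\qquad\frac{r_{j+M}}{1-tr_{j+M}}-\frac{r_j'}{1-tr'_j}\ge0 .
\]
The $M$ lowest points $s_j$ contribute at least $2M/t$, and the $M$ highest points $s'_j$ at least $2M/(1-t)$. The unpaired $r_j$ contribute a non-negative amount. The unpaired $r'_j$ contribute at least $-M/(1-t)$, and the tilt at least $-M/t$. The total is positive.
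\end{proof}

\begin{lemma}\label{pinsker}
There is a Borel set $\X_0$ of full measure that satisfies~(\ref{hopf}).
\end{lemma}

\begin{proof}
For Lebesgue almost every $c$, we have $\M(|z_j-c|<\delta)=O(\delta)$ for all $j$. Choose an increasing generating sequence of finite partitions, each defined by finitely many such cuts. By the Borel--Cantelli lemma, almost no orbit approaches a cut at an exponential rate. So two asymptotic polygons outside a null set have, for each partition, itineraries that eventually agree in the corresponding direction of time. Hence they are not separated by the tail algebra of the partition in that direction.

By the Rokhlin--Sinai theorem~\cite{rs,gla}, $\Pi$ is generated modulo null sets by the future tail algebras of these partitions, and also by their past tail algebras. Since $\mathcal F$ is countable, it remains to discard countably many null sets.
\end{proof}

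\begin{thebibliography}{99}
\small
\bibitem{ag} A. Aggarwal, \emph{Effective velocities in the Toda lattice}, arXiv:2503.11407.
\bibitem{agl} M. Aizenman, S. Goldstein, J. Lebowitz, \emph{Ergodic properties of an infinite one dimensional hard rod system}, Comm. Math. Phys. 39 (1975).
\bibitem{bgs} M. Bertola, M. Gekhtman, J. Szmigielski, \emph{The Cauchy two-matrix model}, Comm. Math. Phys. 287 (2009).
\bibitem{bir} G. Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957).
\bibitem{cfs} I. Cornfeld, S. Fomin, Ya. Sinai, \emph{Ergodic Theory}, Springer, 1982.
\bibitem{cs} D. Croydon, M. Sasada, \emph{Detailed balance and invariant measures for discrete KdV- and Toda-type systems}, arXiv:2007.06203.
\bibitem{de} I. Dumitriu, A. Edelman, \emph{Matrix models for beta ensembles}, J. Math. Phys. 43 (2002).
\bibitem{fl} U. Fidalgo Prieto, G. L\'opez Lagomasino, \emph{Nikishin systems are perfect}, Constr. Approx. 34 (2011).
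\bibitem{gla} E. Glasner, \emph{Ergodic Theory via Joinings}, Amer. Math. Soc., 2003, Chapter 18.
\bibitem{gl} M. Glick, \emph{The pentagram map and $Y$-patterns}, Adv. Math. 227 (2011).
\bibitem{hol} R. Holley, \emph{Remarks on the FKG inequalities}, Comm. Math. Phys. 36 (1974).
\bibitem{iz} A. Izosimov, \emph{Pentagram maps and refactorization in Poisson-Lie groups}, Adv. Math. 404 (2022).
\bibitem{kv} R. Kedem, P. Vichitkunakorn, \emph{$T$-systems and the pentagram map}, J. Geom. Phys. 87 (2015).
\bibitem{ks} B. Khesin, F. Soloviev, \emph{Integrability of higher pentagram maps}, Math. Ann. 357 (2013).
\bibitem{kmv} R. Killip, J. Murphy, M. Visan, \emph{Invariance of white noise for KdV on the line}, Invent. Math. 222 (2020).
\bibitem{koo} P. Koosis, \emph{Introduction to $H_p$ Spaces}, 2nd ed., Cambridge Univ. Press, 1998.
\bibitem{loeb} P. Loeb, \emph{Conversion from nonstandard to standard measure spaces and applications in probability theory}, Trans. Amer. Math. Soc. 211 (1975).
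\bibitem{kdv} \emph{Mixing of the white noise KdV flow on the line}, preprint, arXiv:2612.17147.
\bibitem{ost10} V. Ovsienko, R. Schwartz, S. Tabachnikov, \emph{The pentagram map: a discrete integrable system}, Comm. Math. Phys. 299 (2010).
\bibitem{ost13} V. Ovsienko, R. Schwartz, S. Tabachnikov, \emph{Liouville--Arnold integrability of the pentagram map on closed polygons}, Duke Math. J. 162 (2013).
\bibitem{rs} V. Rokhlin, Ya. Sinai, \emph{Construction and properties of invariant measurable partitions}, Dokl. Akad. Nauk SSSR 141 (1961).
\bibitem{s92} R. Schwartz, \emph{The pentagram map}, Experiment. Math. 1 (1992).
\bibitem{s08} R. Schwartz, \emph{Discrete monodromy, pentagrams, and the method of condensation}, J. Fixed Point Theory Appl. 3 (2008).
\bibitem{sw} B. Simon, T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986).
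\bibitem{sol} F. Soloviev, \emph{Integrability of the pentagram map}, Duke Math. J. 162 (2013).
\bibitem{sp} H. Spohn, \emph{Generalized Gibbs ensembles of the classical Toda chain}, J. Stat. Phys. 180 (2020).
\bibitem{st} T. J. Stieltjes, \emph{Recherches sur les fractions continues}, Ann. Fac. Sci. Toulouse 8 (1894).
\bibitem{we} M. Weinreich, \emph{The algebraic dynamics of the pentagram map}, Ergodic Theory Dynam. Systems 43 (2023).
\end{thebibliography}

\end{document}
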